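\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\W}{\mathcal W}
\newcommand{\Sc}{\mathcal S}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\N}{\mathcal N}
\newcommand{\C}{\mathcal C}
\newcommand{\M}{\mathcal M}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\kap}{\kappa_{(P^4,P^3)}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{\bf The optimal integral pinching for four-manifolds\\ with umbilic boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a compact four-manifold with umbilic boundary and positive Yamabe invariant is diffeomorphic to the ball if its total $(Q,T)$-curvature is larger than $\frac1{16}\int|W|^2$. The constant is optimal, and we describe the case of equality. The same argument proves a conjecture of Chang, Gursky and Zhang: a closed oriented four-manifold with positive Yamabe invariant and $\int Q>\frac1{16}\int|W|^2$ is diffeomorphic to $S^4$ or $\CP^2$. The main new tool is a sharp gap theorem for the self-dual Weyl curvature of Bach-flat metrics. As an application, we show that a class of conformally compact Einstein manifolds known to be homology balls consists of standard balls.
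\end{abstract}

\begin{center}
{\bf AMS subject classification: 53C20, 53C21, 53C24, 53C25}
\end{center}

\section{Introduction}

A differentiable sphere theorem recognizes a standard smooth manifold from an inequality on its curvature. In dimension four the inequality can be taken to be integral and conformally invariant. Let $W_g$, $E_g$ and $R_g$ be the Weyl tensor, the trace-free Ricci tensor and the scalar curvature of a metric $g$, let $|\cdot|$ be the tensor norm, and let
$$
Q_g=-\frac1{12}\Delta_gR_g+\frac1{48}R_g^2-\frac14|E_g|^2
$$
be the $Q$-curvature. Building on Margerin's pointwise theorem \cite{Ma}, Chang, Gursky and Yang \cite{CGY03} proved the following.

\begin{thm}[Chang--Gursky--Yang]
A closed four-manifold with positive Yamabe invariant and $\int Q_g\,dV_g>\frac18\int|W_g|^2dV_g$ is diffeomorphic to $S^4$ or $\mathbb{RP}^4$.
\end{thm}

Here the constant $\frac18$ is dictated by $\CP^2$. On a manifold $M$ with boundary, the total $Q$-curvature is replaced by the conformal invariant
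$$
\kap=\int_MQ_g\,dV_g+\oint_{\partial M}T_g\,dS_g,
$$
where $T_g$ is the boundary curvature of Chang and Qing \cite{CQ}. The Yamabe invariant $Y(M,\partial M,[g])$ is positive exactly when $[g]$ contains a metric with positive scalar curvature and minimal boundary \cite{Es}. If the boundary is umbilic, it is totally geodesic for such a metric. In that case \cite[Section 4]{CN}
\begin{equation}\label{kappa}
\kap=\int_M\Big(\frac1{48}R_g^2-\frac14|E_g|^2\Big)dV_g .
\end{equation}
The four-dimensional theorem of Catino and Ndiaye \cite{CN} reads as follows.

\begin{thm}[Catino--Ndiaye]\label{thCN}
Let $(M,g)$ be a compact four-manifold with umbilic boundary and $Y(M,\partial M,[g])>0$. If $\kap>\frac18\int_M|W_g|^2dV_g$, then $M$ carries a metric of constant positive curvature with totally geodesic boundary.
\end{thm}

Since $\CP^2$ is not a double, it does not obstruct a better constant here. Indeed, Zhang \cite[Theorem 1.2]{Zh} obtained topological information in a range twice as large.

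\begin{thm}[Zhang]\label{thZ}
Let $(M,g)$ be a compact oriented four-manifold with umbilic boundary and $Y(M,\partial M,[g])>0$. If $\kap>\frac1{16}\int_M|W_g|^2dV_g$, then $M$ is a homology ball, $\partial M$ is a homology sphere, and the double of $M$ is homeomorphic to $S^4$.
\end{thm}

This conclusion determines neither $M$ nor its boundary. Our first result determines both, and includes the case of equality. All manifolds in this paper are connected.

\begin{thm}\label{main}
Let $(M,g)$ be a compact four-manifold with non-empty umbilic boundary and $Y(M,\partial M,[g])>0$.
\begin{enumerate}
\item[\rm(i)] If
$$
\kap>\frac1{16}\int_M|W_g|^2dV_g,
$$
then $M$ is diffeomorphic to the hemisphere $S^4_+$, that is, to the closed four-ball.
\item[\rm(ii)] If $\kap=\frac1{16}\int_M|W_g|^2dV_g>0$, then either $M$ is diffeomorphic to $S^4_+$, or $g$ is conformal to a metric isometrically covered by the product $S^2\times S^2_+$ of a unit sphere and a unit hemisphere.
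\end{enumerate}
\end{thm}

\begin{rem}
{\rm The constant is optimal, because $S^2\times S^2_+$ has $\kap=\frac83\pi^2$ and $\int|W|^2=\frac{128}3\pi^2$. Umbilicity cannot be dropped: the flat product of a circle and a unit three-ball has positive Yamabe invariant, $W=0$, $Q=0$ and $T=\frac29$.}
\end{rem}

\medskip

For closed manifolds, Chang, Gursky and Zhang \cite[Conjecture 1.2]{CGZ} conjectured that $S^4$ and $\CP^2$ are the only oriented manifolds in the same range. They proved this when $b_2>0$ and $\frac18$ is lowered by a small non-explicit amount. Recently Lai \cite{La} removed the hypothesis on $b_2$, again for a small non-explicit amount. We prove the whole conjecture.

\begin{thm}\label{closed}
Let $(X,g)$ be a closed oriented four-manifold with positive Yamabe invariant. If $\int_XQ_g\,dV_g>\frac1{16}\int_X|W_g|^2dV_g$, then $X$ is diffeomorphic to $S^4$ or $\CP^2$.
\end{thm}

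Theorem \ref{main} does not follow by applying Theorem \ref{closed} to the double, since many contractible four-manifolds have $S^4$ as their double. We shall prove an equivariant statement which contains both.

\medskip

The key point is a gap theorem for Bach-flat metrics, the critical points of $\int|W|^2$.

\begin{thm}\label{gap}
Let $(X,g)$ be a closed oriented Bach-flat four-manifold with positive Yamabe invariant. If $W^+_g\not\equiv0$, then
\begin{equation}\label{gapeq}
\int_XQ_g\,dV_g\le\frac18\int_X|W_g^+|^2dV_g .
\end{equation}
If equality holds, then $g$ is conformal to an Einstein metric with positive scalar curvature and parallel $W^+$.
\end{thm}

Equality holds for positive K\"ahler--Einstein metrics. Inequality \eqref{gapeq} was proved by Gursky when $b_2^+>0$ \cite{Gu98} and when $\delta W^+=0$ \cite{Gu00}; for Einstein metrics see also \cite{GL}. For Bach-flat metrics, the rigidity theorem of \cite{CGY03} involves the whole Weyl tensor in place of $W^+$. The linearized problem at an anti-self-dual metric was studied by Gover and Gursky \cite{GG}.

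\medskip

As an application we improve a theorem of Chang, Qing and Yang \cite{CQY}. Under the hypotheses below they showed that $M$ is a homology ball, and they obtained the diffeomorphism type when $V>\frac{2\pi^2}3\chi(M)$.

\begin{cor}\label{cce}
Let $g_+$ be a smoothly conformally compact Einstein metric on the interior of a compact four-manifold $M$, with conformal infinity of positive Yamabe type. If its renormalized volume satisfies $V>\frac{4\pi^2}9\chi(M)$, then $M$ is diffeomorphic to the ball and $\partial M$ to $S^3$.
\end{cor}

To prove Theorem \ref{gap} we choose a conformal metric by solving a linear equation of Paneitz type, which incorporates Gursky's modified scalar curvature \cite{Gu00}. The use of a fourth order gauge together with a Weitzenb\"ock formula for $\delta W^+$ is inspired by \cite{GG}. The new device is a weight in that formula, given by the least supersolution of a Schr\"odinger operator lying above $|W^+|$. We then pass to arbitrary metrics by a fourth order flow, as Streets \cite{St12}, Bour \cite{Bo} and Lai \cite{La} did under stronger pinching. Starting the flow at almost minimizers allows us to exclude all singularities.

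\medskip

Section 2 contains notation, the results we quote, and the Weitzenb\"ock formula. Theorem \ref{gap} is proved in Section 3 and Theorem \ref{closed} in Section 4. Section 5 contains the proofs of Theorem \ref{main} and Corollary \ref{cce}.

\section{Preliminaries and notations}

Throughout, $X$ is a closed oriented four-manifold, and we omit volume elements. We set
$$
\W^\pm=\frac14\int|W^\pm|^2,\qquad \W=\W^++\W^-,\qquad \E=\frac12\int|E|^2,\qquad \Sc=\frac1{24}\int R^2-\E=2\int Q .
$$
The Gauss--Bonnet and signature formulas are
\begin{equation}\label{GB}
8\pi^2\chi=\W+\Sc,\qquad 12\pi^2\tau=\W^+-\W^- .
\end{equation}
The hypothesis of Theorem \ref{closed} is $\W<2\Sc$, or equivalently $\Sc>\frac83\pi^2\chi$. Inequality \eqref{gapeq} is $\Sc\le\W^+$. The Paneitz operator $P$ satisfies $Pu+2Q_g=2Q_{e^{2u}g}\,e^{4u}$. The Yamabe invariant is
$$
Y=\inf_{v\ne0}\ \|v\|_{L^4}^{-2}\int\big(6|\n v|^2+Rv^2\big).
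$$

We shall use the following three theorems.

\begin{thm}\label{known}
Assume that $(X,g)$ has $Y>0$ and $\Sc>0$.
\begin{enumerate}
\item[\rm(i)] The group $\pi_1(X)$ is finite, and $[g]$ contains a smooth metric with $R>0$ and $Q>0$.
\item[\rm(ii)] The operator $P$ is non-negative and its kernel consists of the constants.
\item[\rm(iii)] If $\W<2\Sc$, then $b_2(X)\le1$.
\end{enumerate}
\end{thm}

Part (i) is in \cite{CGY02}: the metric is the solution of equation $(*)_\delta$ in Section 4 there, with $\delta=\frac23$ (see also \cite[Theorem 1.1]{Le}). Part (ii) is in \cite{Gu99}, and part (iii) is in \cite[Section 2]{CGZ}.

\begin{thm}[Bour {\cite[Theorems 1.4 and 1.11]{Bo}}]\label{bour}
Let $0<\e<1$ and $\F_\e=(1-\e)\W+\e\E$. Suppose that $Y(g_0)>0$ and $\F_\e(g_0)\le(1-\e)8\pi^2\chi(X)$. The flow $\partial_tg=-2\n\F_\e(g)$ has a unique maximal solution $g_t$ starting at $g_0$, and one of the following holds.
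\begin{enumerate}
\item[\rm(a)] The solution exists for all time, and a sequence $g_{t_i}$ converges smoothly, modulo diffeomorphisms, to a critical metric of $\F_\e$ on $X$.
\item[\rm(b)] A sequence of rescalings of metrics $g_{t_i}$ converges, in the pointed smooth topology, to a complete, non-compact, non-flat, Bach-flat and scalar-flat manifold.
\end{enumerate}
\end{thm}

\begin{thm}\label{ale}
Let $Z$ be a complete non-compact oriented four-manifold which is Bach-flat and scalar-flat. Assume that $\int|Rm|^2<\infty$, and that $\|v\|_{L^4}\le C\|\n v\|_{L^2}$ for compactly supported $v$. Then $Z$ has finitely many ends. Each end is modelled on $\mathbb R^4/\Gamma$, for a finite group $\Gamma\subset SO(4)$ acting freely on $S^3$, and has coordinates in which $\partial^k(g_{ij}-\delta_{ij})=O(|x|^{-2-k})$ for all $k\ge0$.
\end{thm}

The existence of the asymptotically locally Euclidean ends is due to Tian and Viaclovsky \cite[Theorem 1.1]{TV05}, whose hypothesis on $b_1$ is removed in \cite{TV08}. The decay rate is due to Streets \cite{St10}; see also \cite[Theorem 1.2]{AV}.

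\medskip

We also need two standard lemmas. For a finite group $G$ of isometries, let $Y_G\ge Y$ be the infimum of the Yamabe quotient over $G$-invariant functions.

\begin{lem}\label{yam}
Assume $Y>0$. The infimum of $\int R^2$ over the $G$-invariant metrics of $[g]$ is at most $Y_G^2$. If $G$ fixes a point, then $Y_G^2\le24\cdot16\pi^2$. In particular $\Sc\le Y^2/24\le16\pi^2$.
\end{lem}

\begin{proof}
For $2<s<4$, minimize $\int(6|\n v|^2+Rv^2)$ among invariant functions with $\|v\|_{L^s}=1$. The minimum $Y_s>0$ is attained by a smooth positive $v$, and $\limsup_{s\to4}Y_s\le Y_G$. For the metric $v^2g$, the integral of the squared scalar curvature equals $Y_s^2\int v^{2s-4}\le Y_s^2\,\mathrm{Vol}(g)^{(4-s)/s}$. This gives the first claim. The second follows by concentrating radial test functions at the fixed point.
\end{proof}

\begin{lem}\label{reg}
Let $g$ be a $C^{1,1}$ metric on $X$ whose Bach tensor vanishes as a distribution. After a $C^2$ change of charts, $g$ is conformal to a smooth Bach-flat metric.
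\end{lem}

\begin{proof}
On a small ball, solve $-6\Delta v+Rv=0$ with $v>0$. The metric $v^2g$ is scalar-flat, and it belongs to every $W^{2,p}$, also in its harmonic coordinates. Its Bach equation reads $\Delta Ric=Rm*Ric$. Elliptic regularity gives $Ric\in W^{1,p}$, so the metric is in $W^{3,p}$, and by iteration it is smooth. On an overlap, $v_1/v_2$ is harmonic for $v_2^2g$. Hence this ratio and the transition maps are smooth, and we can patch the conformal factors with a partition of unity. (More general results are in \cite{ACR}.)
\end{proof}

\medskip

We now set up the calculus for $W^+$. We identify a two-form $\omega$ with the skew endomorphism $I$ given by $\omega(v,w)=\la Iv,w\ra$. Let $e_j$ be a local orthonormal frame. Let $I_1,I_2,I_3$ and $K_1,K_2,K_3$ be frames of $\Lambda^+$ and $\Lambda^-$ consisting of anticommuting complex structures, with $I_1I_2=I_3$. The $I_k$ commute with the $K_n$. The sixteen endomorphisms $\mathrm{Id},I_k,K_n,I_kK_n$ are orthogonal and have squared norm $4$. Repeated indices are summed, and derivatives are covariant.

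The curvature operator sends $I_k$ to
$$
F_k=(a_{kl}+r\delta_{kl})I_l+B_k,\qquad B_k=B_{kn}K_n,\qquad r=\frac R{12},
$$
where the symmetric trace-free matrix $a$ represents $W^+$. With matrix norms, $|a|^2=\frac14|W^+|^2$, $E=-I_kB_k$ and $|E|^2=4|B|^2$. We put
$$
\alpha=\frac{|a|}{\sqrt6},\qquad \rho=r-\alpha .
$$
The eigenvalues of $a$ lie in $[-2\alpha,2\alpha]$, and $\mathrm{tr}\,a^3\le\alpha|a|^2$. Moreover $Q=-\Delta r+3r^2-|B|^2$.

Let $\C\subset TX\otimes\Lambda^+$ be the bundle of triples of vectors $\phi=(\phi_1,\phi_2,\phi_3)$ with $I_k\phi_k=0$, and write $a(\phi,\phi)=a_{kl}\la\phi_k,\phi_l\ra$. The divergence of $W^+$ is represented by the section
$$
\psi_k=I_l\n a_{kl}
$$
of $\C$. For $U=(U_{jk})\in T^*X\otimes\C$, where each $U_{jk}$ is a vector, define
$$
D^0(U)_k=\la U_{jk},e_j\ra,\qquad D^-(U)_{kn}=\la U_{jk},K_ne_j\ra,\qquad \tilde D^+(U)_{kl}=\la U_{jk},I_le_j\ra,
$$
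and let $D^+(U)$ be the symmetric part of $\tilde D^+(U)$. The relation $I_kU_{jk}=0$ shows that $\tilde D^+$ is trace-free and that $|\tilde D^+|^2=|D^+|^2+\frac12|D^0|^2$.

In this notation, the second Bianchi identity and the classical Weitzenb\"ock formula for $W^+$ (see \cite{De} and \cite[Chapter 16]{Be}) are
\begin{align}
&(\n_jB_k)e_j=\psi_k+I_k\n r,\label{bianchi}\\
&D^0(\n\psi)=0,\qquad D^+(\n\psi)=\Delta a-6ra+6a^2-2|a|^2\mathrm{Id}.\label{weitz}
\end{align}
The Bach tensor is a multiple of $\n^p\n^qW^+_{ipjq}+\frac12E^{pq}W^+_{ipjq}$ (see \cite{De}). The inner product of this tensor with $I_kK_n$ is $-\big(D^-(\n\psi)+2aB\big)_{kn}$. Hence a metric is Bach-flat if and only if
\begin{equation}\label{bach}
D^-(\n\psi)=-2aB .
\end{equation}

We introduce two quadratic forms on $T^*X\otimes\C$, and use the same letters for the associated symmetric bilinear forms:
\begin{align*}
q(U)&=|U|^2-\tfrac38\big(|D^0U|^2+|D^-U|^2\big)-\tfrac14|D^+U|^2,\\
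\N(U)&=2q(U)+\tfrac32|D^+U|^2-\tfrac94|D^-U|^2-\tfrac34|D^0U|^2 .
\end{align*}

\begin{lem}\label{alg}
\begin{enumerate}
\item[\rm(i)] The form $q$ is non-negative.
\item[\rm(ii)] If $V=\xi\otimes\phi$, then $\N(V)=0$ and $8q(V)=5|V|^2-2|D^+V|^2$.
\item[\rm(iii)] For $\phi\in\C$ we have $a(\phi,\phi)\le\alpha|\phi|^2$.
\item[\rm(iv)] Every section $\phi$ of $\C$ of class $W^{1,2}$ satisfies
$$
\int\Big(\N(\n\phi)+12r|\phi|^2-12a(\phi,\phi)\Big)=0 .
$$
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $h_k=x_k\mathrm{Id}+y_{kn}K_n+z_{kl}I_l$, with $z$ symmetric and trace-free. The projection of $(h_ke_j)$ onto $T^*X\otimes\C$ has squared norm
$$
\sum_{j,k}|h_ke_j|^2-\frac13\sum_j|I_kh_ke_j|^2=\frac83\big(|x|^2+|y|^2\big)+4|z|^2 .
$$
Its inner product with $U$ is $\la x,D^0U\ra+\la y,D^-U\ra+\la z,D^+U\ra$. Take $x=\frac38D^0U$, $y=\frac38D^-U$, $z=\frac14D^+U$ and apply the Cauchy--Schwarz inequality.

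(ii) For each $k$, expand the endomorphism $e_j\mapsto U_{jk}$ in the basis $\mathrm{Id},I_l,K_n,I_lK_n$. This gives
\begin{align*}
\N_1(U)&:=|U|^2-|D^0U|^2-|D^-U|^2=\la I_le_i,e_j\ra\la U_{ik},I_lU_{jk}\ra,\\
\N_2(U)&:=|U|^2-|D^0U|^2-|\tilde D^+U|^2=\la K_ne_i,e_j\ra\la U_{ik},K_nU_{jk}\ra .
\end{align*}
Both forms vanish on $\xi\otimes\phi$, and $\N=3\N_1-\N_2$. Both claims follow.

(iii) Substituting $\phi_1=I_3\phi_2-I_2\phi_3$ gives, for every $K\in\Lambda^-$,
\begin{equation}\label{cyc}
2\la\phi_3,I_1\phi_2\ra=2|\phi_1|^2-|\phi|^2,\qquad 2\la\phi_3,K\phi_2\ra=\la\phi_k,I_1K\phi_k\ra,
\end{equation}
and the same holds after cyclic permutations. Applying the Cauchy--Schwarz inequality to the first identity yields $2\sum_k|\phi_k|^4\le|\phi|^4$, that is, $\sum_k(|\phi_k|^2-\frac13|\phi|^2)^2\le\frac16|\phi|^4$. Choosing the frame so that $a$ is diagonal, we get (iii).

(iv) We may assume that $\phi$ is smooth. The operator $\la I_le_i,e_j\ra\n_i\n_j$ acts on vector fields as $-F_l$ and on $\Lambda^+$ as $-[F_l,\cdot\,]$. The same is true for $K_n$ and its image $\bar F_n$ under the curvature operator. The self-dual part of $\bar F_n$ is $B_{kn}I_k$, and $I_lF_l=K_n\bar F_n=-Ric$. Write $Ric(\phi,\phi)=\la Ric\,\phi_k,\phi_k\ra$, and likewise for $E$. Integrating by parts and using \eqref{cyc}, we find
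\begin{align*}
\int\N_1(\n\phi)&=\int\Big(-Ric(\phi,\phi)+2(a_{lp}+r\delta_{lp})\,\epsilon_{pmk}\la\phi_k,I_l\phi_m\ra\Big)\\
&=\int\Big(-5r|\phi|^2+4a(\phi,\phi)-E(\phi,\phi)\Big),\\
\int\N_2(\n\phi)&=\int\Big(-Ric(\phi,\phi)+2\epsilon_{pmk}\la\phi_k,B_p\phi_m\ra\Big)=\int\Big(-3r|\phi|^2-3E(\phi,\phi)\Big).
\end{align*}
The terms containing $E$ cancel in $3\N_1-\N_2$.
\end{proof}

\section{Bach-flat four-manifolds}

In this section we prove Theorem \ref{gap}. Thus $(X,g)$ is Bach-flat, and we assume
\begin{equation}\label{hyp}
Y>0,\qquad 0<\W^+\le\Sc .
\end{equation}
We must show that $\W^+=\Sc$ and that $g$ is conformal to a positive Einstein metric with parallel $W^+$. The first step does not use the Bach equation.

\begin{pro}[Choice of the conformal metric]\label{gauge}
There is a function $u$, belonging to $W^{3,p}$ for all $p<\infty$, such that the metric $e^{2u}g$ satisfies one of the following:
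\begin{enumerate}
\item[\rm(a)] $\rho\equiv0$ and $B\equiv0$;
\item[\rm(b)] $\rho>0$ and, in the weak sense,
\begin{equation}\label{super}
-\Delta\rho+3\rho^2+6\alpha\rho\ge|B|^2 .
\end{equation}
\end{enumerate}
\end{pro}

\begin{proof}
By Theorem \ref{known} we may assume that $R_g>0$ and $Q_g>0$. For $t\in[0,1]$ and any metric in $[g]$, put $\rho_t=r-t\alpha$ and
$$
Q^t=-\Delta\rho_t+3\rho_t^2+6t\alpha\rho_t-|B|^2=Q+t\Delta\alpha-3t^2\alpha^2 .
$$
Since $\alpha$ is Lipschitz, $Q^t\in W^{-1,p}$, and its integral is $\frac12(\Sc-t^2\W^+)$. Under the change $g\mapsto e^{2u}g$, the function $\alpha$ becomes $e^{-2u}\alpha$. Therefore the transformation law of $Q^t$ is affine in $u$:
$$
e^{4u}Q^t_{e^{2u}g}=Q^t_g+L_tu,\qquad L_tu=\tfrac12Pu-2t\,\mathrm{div}(\alpha\n u).
$$
By Theorem \ref{known}(ii), $L_t$ is non-negative and its kernel consists of the constants. It is a compact perturbation of $\frac12P$. Hence, for $2\le p<\infty$, it is an isomorphism between the mean-zero subspaces of $W^{3,p}$ and $W^{-1,p}$.

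Let $c_t=1-t^2\W^+/\Sc$, and let $u_t$ be the mean-zero solution of $L_tu_t=c_tQ_g-Q_g^t$. Then $u_0=0$, and $t\mapsto u_t$ is continuous in $W^{3,p}$, hence in $C^2$. For the metric $e^{2u_t}g$ we have
$$
-\Delta\rho_t+(3\rho_t+6t\alpha)\rho_t=|B|^2+c_te^{-4u_t}Q_g .
$$
Now $\rho_0>0$, and $c_t>0$ for $t<1$. If $t<1$ and $\rho_t\ge0$, the strong maximum principle for weak supersolutions gives $\rho_t>0$. By continuity, $\rho_t>0$ for all $t<1$, and $\rho_1\ge0$. Since $c_1\ge0$, the maximum principle shows that either $\rho_1>0$ or $\rho_1\equiv0$. In the second case the equation forces $B\equiv0$.
\end{proof}

For the rest of the section we work with the metric $e^{2u}g$. It is of class $C^2$, with $a\in W^{3,p}$ and $B,r\in W^{1,p}$. Approximating $u$ by smooth functions, we see that \eqref{bianchi}--\eqref{bach} hold almost everywhere and that Lemma \ref{alg} remains valid. We put
$$
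\mathcal B=\int\alpha|B|^2 .
$$
The next estimate comes from pairing the Bach tensor with $E$, as in \cite{CGY03}.

\begin{pro}[First order estimate]\label{first}
We have
$$
\int\big(|\n a|^2+6\rho|a|^2\big)\le\int|\psi|^2\le4\mathcal B .
$$
\end{pro}

\begin{proof}
Integration by parts gives $\int|\psi|^2=-\int\la D^+(\n\psi),a\ra$. So the first inequality follows from \eqref{weitz} and $\mathrm{tr}\,a^3\le\alpha|a|^2$. By \eqref{bach}, \eqref{bianchi} and $I_k\psi_k=0$,
$$
2\int\la aB,B\ra=-\int\la\n_j\psi_k,B_ke_j\ra=\int\la\psi_k,\psi_k+I_k\n r\ra=\int|\psi|^2 .
$$
Finally, $\la aB,B\ra\le2\alpha|B|^2$.
\end{proof}

Suppose now that we are in case (b) of Proposition \ref{gauge}. Let $\lambda$ be the minimizer of $\int(|\n v|^2+3\rho v^2)$ among the functions $v\in W^{1,2}$ with $v\ge\alpha$. Since $\alpha$ is a competitor,
\begin{equation}\label{comp}
\int\big(|\n\lambda|^2+3\rho\lambda^2\big)\le\int\big(|\n\alpha|^2+3\rho\alpha^2\big).
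\end{equation}
The function $\lambda$ is a non-negative, non-zero supersolution of $-\Delta+3\rho$. By the weak Harnack inequality, $\lambda\ge c$ for some $c>0$. We can therefore raise the obstacle on $\{\alpha<c/2\}$, keeping it at most $c/2$ there, so that it becomes $C^2$; this does not change the minimizer. By the regularity theory for the obstacle problem \cite[Chapter IV]{KS}, $\lambda\in W^{2,p}$ for all $p<\infty$, and
$$
\mu:=-\Delta\lambda+3\rho\lambda\ge0
$$
vanishes almost everywhere outside the contact set $\{\lambda=\alpha\}$. Almost everywhere on the contact set, $\n\lambda=\n\alpha$ and $\Delta\lambda=\Delta\alpha$.

\begin{pro}[Second order estimate]\label{second}
In case {\rm(b)} we have $\int\rho\mu\le\frac13\mathcal B$.
\end{pro}

\begin{proof}
Put $\xi=\n\log\lambda$, $U=\n\psi$ and $V=\xi\otimes\psi$. Apply Lemma \ref{alg}(iv) to $\phi=\lambda^{-1/2}\psi$, for which $\n\phi=\lambda^{-1/2}(U-\frac12V)$. By parts (ii) and (iii) of that lemma,
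$$
\int\frac1\lambda\Big(\N(U)-\N(U,V)+12\rho|\psi|^2\Big)\le0 .
$$
Multiplying $\mu\ge0$ by $|\psi|^2\lambda^{-2}$ and integrating by parts gives
$$
\int\frac1\lambda\Big(2|V|^2-2\la U,V\ra-3\rho|\psi|^2\Big)\le0 .
$$
Add three times the second inequality to the first, and discard the term $3\rho|\psi|^2$. Since $D^0U=0$, the definitions of $q$ and $\N$ and Lemma \ref{alg}(ii) give the identity
\begin{multline*}
\N(U)-\N(U,V)-6\la U,V\ra+6|V|^2\\
=2q(U-2V)+\tfrac32|D^+(U-V)|^2+|V|^2+\tfrac12|D^+V|^2-\tfrac94|D^-U|^2 .
\end{multline*}
Using $q\ge0$, the Bach equation \eqref{bach} and $\alpha\le\lambda$, we conclude that
\begin{equation}\label{weighted}
\int\frac{|D^+(U-V)|^2}\lambda\le\frac32\int\frac{|D^-U|^2}\lambda=6\int\frac{|aB|^2}\lambda\le24\,\mathcal B .
\end{equation}

We now bound the left-hand integrand from below on the contact set. There $\alpha>0$, and we write $a=|a|\hat a$. Almost everywhere on this set, $\xi=\n\log|a|$ and $-\Delta\alpha/\alpha=\mu/\lambda-3\rho$. By \eqref{weitz},
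$$
-\la D^+U,a\ra\ge|a|^2\Big(-\frac{\Delta\alpha}\alpha+|\n\hat a|^2+6\rho\Big)=|a|^2\Big(\frac\mu\lambda+3\rho+|\n\hat a|^2\Big).
$$
Next, $\psi_k=|a|\,(\hat a_{kl}I_l\xi+I_l\n\hat a_{kl})$. The first triple in the parentheses has norm $|\xi|$, and the second has norm at most $\sqrt3\,|\n\hat a|$. Hence
$$
\la D^+V,a\ra=\la\psi_k,a_{kl}I_l\xi\ra\ge|a|^2\big(|\xi|^2-\sqrt3\,|\xi||\n\hat a|\big)\ge-\tfrac34|a|^2|\n\hat a|^2 .
$$
Adding the two inequalities gives $-\la D^+(U-V),a\ra\ge|a|^2(\mu/\lambda+3\rho)$. As $|a|^2=6\lambda^2$ on the contact set,
$$
\frac{|D^+(U-V)|^2}\lambda\ge6\lambda\Big(\frac\mu\lambda+3\rho\Big)^2\ge72\,\rho\mu .
$$
Outside the contact set $\mu=0$, so the proposition follows from \eqref{weighted}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gap}]
We first exclude case (b). Testing \eqref{super} with $\lambda$ gives
$$
\mathcal B\le\int\lambda|B|^2\le\int\rho\mu+6\int\rho\alpha\lambda .
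$$
By \eqref{comp}, Kato's inequality $6|\n\alpha|^2\le|\n a|^2$ and Proposition \ref{first},
\begin{align*}
6\int\rho\alpha\lambda+\int|\n\lambda|^2&\le\int\big(3\rho\alpha^2+3\rho\lambda^2+|\n\lambda|^2\big)\le\int\big(|\n\alpha|^2+6\rho\alpha^2\big)\\
&\le\frac16\int\big(|\n a|^2+6\rho|a|^2\big)\le\frac23\,\mathcal B .
\end{align*}
Together with Proposition \ref{second}, this yields $\mathcal B+\int|\n\lambda|^2\le\mathcal B$. So $\lambda$ is constant and all the inequalities above are equalities. Then $\mu=3\rho\lambda>0$, so $\alpha=\lambda$ everywhere. Equality in Kato's inequality now gives $\n a=0$, and hence $\psi=0$. Since $\rho|a|^2>0$, this contradicts Proposition \ref{first}.

We are therefore in case (a). The metric is Einstein, so its scalar curvature is constant and $u$ is smooth. From $r=\alpha$ we get $r>0$ and $\Sc=6\int r^2=\W^+$. Finally $\mathcal B=0$, so Proposition \ref{first} gives $\n W^+=0$.
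\end{proof}

\section{Closed four-manifolds}

We prove the following equivariant statement. Theorem \ref{closed} is the case of the trivial group.

\begin{thm}\label{equiv}
Let $X$ be a closed oriented four-manifold. Let $G$ be either trivial or generated by an orientation-reversing involution which has a fixed point. Assume that $X$ has a $G$-invariant metric $g_0$ with $Y>0$ and $\W<2\Sc$. Then either $X$ is diffeomorphic to $S^4$ and has a $G$-invariant round metric, or $G$ is trivial and $X$ is diffeomorphic to $\CP^2$.
\end{thm}

By Theorem \ref{known}, the universal cover of $X$ is compact. It satisfies the same curvature hypotheses, so its Euler characteristic is at most $3$. Since $\chi(X)\ge2$, the manifold $X$ is simply connected. After choosing the orientation, only two cases remain:
\begin{enumerate}
\item[(S)] $X$ is an integral homology sphere, so that $\chi=2$ and $\tau=0$;
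\item[(P)] $\chi=3$, $\tau=1$, and $G$ is trivial.
\end{enumerate}

Fix $w$ with $\W(g_0)<w<\frac{16}3\pi^2\chi$, and put $s=8\pi^2\chi-w$. Let $\M$ be the set of smooth $G$-invariant metrics with $Y>0$, and define
$$
m_\e=\inf_\M\F_\e,\qquad \M_\e=\{g\in\M:\ \F_\e(g)\le m_\e+\e^2\}.
$$
Since $\F_\e(g_0)\to\W(g_0)$ as $\e\to0$, we can choose $\e_0\in(0,1)$ such that
\begin{equation}\label{eps}
s-\e_0>\tfrac83\pi^2\chi,\qquad m_\e+\e^2\le(1-\e)w\quad\text{for }0<\e\le\e_0 .
\end{equation}

\begin{lem}[Almost minimizers]\label{almost}
Let $0<\e\le\e_0$. The flow of Theorem \ref{bour} preserves $\M_\e$, and every $g\in\M_\e$ satisfies
\begin{equation}\label{bounds}
\W\le w,\qquad \frac{Y^2}{24}\ge\Sc\ge s,\qquad \E\le\frac{Y_G^2}{24}-\Sc+\e\le16\pi^2-\Sc+\e .
\end{equation}
Moreover $\W^-<\frac83\pi^2\chi$, and in case {\rm(S)} the same bound holds for $\W^+$.
\end{lem}

\begin{proof}
The bounds on $\W$, $\W^\pm$, $\Sc$ and $Y$ follow from \eqref{eps}, \eqref{GB} and Lemma \ref{yam}. If $\tilde g\in[g]$ is $G$-invariant, then $\F_\e(g)\le\F_\e(\tilde g)+\e^2$ and $\W(g)=\W(\tilde g)$. So $\E(g)\le\E(\tilde g)+\e$, and Lemma \ref{yam} gives the bound on $\E$.

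The flow preserves $G$-invariance by uniqueness. It does not increase $\F_\e$, so it preserves the bound $\Sc\ge s$. By Lemma \ref{yam}, the continuous function $Y(g_t)$ then never takes values in $(0,\sqrt{24s})$, so it stays positive.
\end{proof}

\begin{pro}[No bubbles]\label{nobubble}
Let $h_i\in\M_{\e_i}$ with $0<\e_i\le\e_0$. No sequence of rescalings of the $h_i$ converges, in the pointed smooth topology, to a complete, non-compact, non-flat, Bach-flat and scalar-flat manifold $Z$.
\end{pro}

\begin{proof}
Suppose that there is such a limit, and give it the limit orientation. By \eqref{bounds}, $Z$ has finite $L^2$ norm of curvature. It also satisfies
\begin{equation}\label{sob}
y\,\|v\|_{L^4}^2\le6\|\n v\|_{L^2}^2\quad\text{for }v\in C_c^\infty(Z),\qquad y:=\limsup Y(h_i)\ge\sqrt{24s}.
\end{equation}
So Theorem \ref{ale} applies.

We claim that the group $\Gamma$ of each end is trivial. Testing \eqref{sob} with truncated Euclidean extremals placed far out on the end gives $s\le16\pi^2/|\Gamma|$. In case (P) we have $s>8\pi^2$, so $|\Gamma|=1$. In case (S) we have $s>\frac{16}3\pi^2$, so $|\Gamma|\le2$. If $|\Gamma|=2$, then $\mathbb{RP}^3$ embeds in the homology sphere $X$, which is impossible by a classical argument, also used in \cite{La}. Namely, by the Mayer--Vietoris sequence $H_1(\mathbb{RP}^3)=\mathbb Z_2$ would be the direct sum of the first homology groups of the two sides. By Alexander duality these two finite groups are isomorphic, a contradiction.

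Let $k$ be the number of ends. Inverting each end and adding a point, we obtain a closed manifold $\hat Z$ with a metric conformal to that of $Z$. Near an added point, this metric satisfies $\partial^j(\hat g-\delta)=O(|x|^{2-j})$. It is therefore $C^{1,1}$, and a cut-off argument shows that its Bach tensor vanishes as a distribution. By Lemma \ref{reg} we may regard $\hat Z$ as a smooth Bach-flat conformal manifold. Points have zero capacity, so \eqref{sob} gives $Y(\hat Z)\ge y>0$.

The Gauss--Bonnet formula on $Z$ reads $8\pi^2(\chi(Z)-k)=\W(Z)-\E(Z)$. Since $\chi(\hat Z)=\chi(Z)+k$, we get
\begin{equation}\label{SZ}
\Sc(\hat Z)=16\pi^2k-\E(Z).
\end{equation}
By \eqref{bounds}, $\E(Z)\le16\pi^2-s+\e_0$, and by Lemma \ref{yam}, $\Sc(\hat Z)\le16\pi^2$. Hence $k=1$ and
$$
\Sc(\hat Z)\ge s-\e_0>\tfrac83\pi^2\chi(X)\ge\W^-(\hat Z).
$$
Theorem \ref{gap}, applied with the reverse orientation, gives $W^-\equiv0$ on $\hat Z$. In case (S) it also gives $W^+\equiv0$.

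By Theorem \ref{known}(i), $b_1(\hat Z)=0$. By the Bochner formula for anti-self-dual two-forms, $b_2^-(\hat Z)=0$. Write $b=b_2(\hat Z)$. Then \eqref{GB} and \eqref{SZ} give
$$
\W^+(\hat Z)=12\pi^2b,\qquad \Sc(\hat Z)=16\pi^2-4\pi^2b,\qquad \E(Z)=4\pi^2b .
$$
If $b=0$, then $Z$ is flat, contrary to assumption. So we are in case (P). There $\Sc(\hat Z)>8\pi^2$, which forces $b=1$. Now $\W^+(\hat Z)=\Sc(\hat Z)=12\pi^2$, and Theorem \ref{gap} shows that $\hat Z$ is conformally Einstein. Einstein metrics are Yamabe minimizers \cite{Ob}, so $y^2/24\le Y(\hat Z)^2/24=12\pi^2$. Since $G$ is trivial, $Y_G=Y$, and \eqref{bounds} and \eqref{eps} give
$$
4\pi^2=\E(Z)\le12\pi^2-s+\e_0<4\pi^2 .
$$
This contradiction proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
For $0<\e\le\e_0$, start the flow at a metric of $\M_\e$. The hypotheses of Theorem \ref{bour} hold by \eqref{eps}. Lemma \ref{almost} and Proposition \ref{nobubble} exclude alternative (b). We obtain a critical metric $\bar g_\e$ of $\F_\e$ which, modulo diffeomorphisms, is a smooth limit of metrics in $\M_\e$. We normalize its volume to be one.

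By \eqref{GB}, $\F_\e$ differs from $\W+\frac\e{24}\int R^2$ by a constant. The trace of the Euler--Lagrange equation is $\Delta R=0$, so $\bar g_\e$ has constant scalar curvature. The remaining equation says that its Bach tensor is a universal multiple of $\e RE$. In particular $\Delta Ric=Rm*Ric$, with coefficients bounded independently of $\e$. By \eqref{bounds}, the scalar curvature is uniformly bounded and the Yamabe invariant is uniformly positive. The resulting Sobolev inequality gives a uniform bound $\mathrm{Vol}\,B(x,t)\ge ct^4$ for $t\le1$. Together with elliptic regularity in harmonic coordinates, this gives smooth subconvergence at any scale where the curvature is bounded.

Let $\e\to0$. If the curvature of $\bar g_\e$ were unbounded, rescaling at its maximum would produce a complete, non-compact, non-flat, Bach-flat and scalar-flat limit. By a diagonal argument, this would contradict Proposition \ref{nobubble}. So the curvature is bounded, and so is the diameter. A subsequence therefore converges smoothly, modulo diffeomorphisms, to a Bach-flat metric $g_\infty$ on $X$. It is also a limit of metrics $h_i\in\M_{\e_i}$ with $\e_i\to0$. By Lemma \ref{almost} it satisfies
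$$
Y>0,\qquad \W^-<\Sc,\qquad \E\le16\pi^2-\Sc .
$$
Theorem \ref{gap} gives $W^-\equiv0$.

In case (P), \eqref{GB} gives $\W^+=\Sc=12\pi^2$. By Theorem \ref{gap}, $g_\infty$ is conformal to a self-dual Einstein metric of positive scalar curvature. By Hitchin's theorem \cite[Theorem 13.30]{Be}, $X$ is diffeomorphic to $\CP^2$.

In case (S), \eqref{GB} gives $W\equiv0$ and $\Sc=16\pi^2$. Hence $\E=0$ and $g_\infty$ is round. For large $i$, the $G$-invariant metric $h_i$ then has positive curvature operator. By Hamilton's theorem \cite{Ha}, the normalized Ricci flow starting at $h_i$ converges to a round metric, and this metric is $G$-invariant.
\end{proof}

\section{Four-manifolds with boundary}

Let $(M,g)$ be as in Theorem \ref{main}. After a conformal change, $R_g>0$ and the boundary is totally geodesic. If $M$ is not orientable, its orientation cover satisfies the same hypotheses. This cover cannot be a ball, because the deck transformation would have a fixed point by Brouwer's theorem. It is therefore enough to prove both parts of the theorem when $M$ is oriented.

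Let $X$ be the double of $M$, with the smooth structure given by Fermi coordinates, and let $\iota$ be the reflection. Since the boundary is totally geodesic, the doubled metric is of class $C^{2,1}$. We still call it $g$. It has positive scalar curvature, and by \eqref{kappa},
$$
\W(X)=\frac12\int_M|W_g|^2,\qquad \Sc(X)=4\kap .
$$

\begin{proof}[Proof of Theorem \ref{main}]
(i) The hypothesis says that $\W<2\Sc$ on $X$. This condition and the condition $R>0$ are open in the $C^2$ topology. So, by smoothing $g$ and averaging over $\iota$, we obtain a smooth $\iota$-invariant metric satisfying both. By Theorem \ref{equiv}, $X$ is a round sphere on which $\iota$ acts isometrically. The fixed set of $\iota$ is the hypersurface $\partial M$, so $\iota$ is the reflection in an equator and $M$ is a hemisphere.

(ii) Now $\W=2\Sc>0$. Suppose that $M$ is not diffeomorphic to $S^4_+$. By the proof of (i) and \eqref{GB}, no $\iota$-invariant metric which is $C^2$-close to $g$ has smaller Weyl energy. So the first variation of $\W$ at $g$ vanishes in all invariant directions. By averaging, it vanishes in all directions. Hence the Bach tensor of $g$ vanishes as a distribution, and by Lemma \ref{reg} the conformal class is smooth and Bach-flat.

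Since $\tau(X)=0$, we have $\W^+=\W^-=\Sc>0$. Theorem \ref{gap}, applied with each orientation, gives a positive Einstein metric in $[g]$ with parallel $W^+$, and one with parallel $W^-$. The class $[g]$ is not that of the round sphere. By Obata's theorem \cite{Ob}, the two metrics therefore agree up to scale, and they are $\iota$-invariant.

This Einstein metric is locally symmetric, and both $W^+$ and $W^-$ are non-zero. Up to scale, its universal cover is the product $S^2\times S^2$ of unit spheres. The preimage of $\partial M$ is a closed embedded totally geodesic hypersurface. Each of its components is the product of one factor with a great circle of the other. Any two such products meet, so there is only one component. Consequently $M$ is covered by $S^2\times S^2_+$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cce}]
A smooth compactification $g$ of $g_+$ has umbilic boundary. It satisfies $Y(M,\partial M,[g])>0$ by a result of Qing \cite{Qi} (see also \cite[Section 2]{Zh}). Anderson's formula \cite{An} states that $8\pi^2\chi(M)=\frac14\int|W|^2+6V$. Comparing it with \eqref{GB} on the double gives $\kap=3V$. Thus the inequality $V>\frac{4\pi^2}9\chi(M)$ is equivalent to $\kap>\frac1{16}\int|W|^2$, and Theorem \ref{main}(i) applies.
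\end{proof}

\begin{thebibliography}{99}

\bibitem{AV} Ache A., Viaclovsky J., {\em Obstruction-flat asymptotically locally Euclidean metrics}, Geom. Funct. Anal. 22 (2012), 832--877.

\bibitem{An} Anderson M., {\em $L^2$ curvature and volume renormalization of AHE metrics on 4-manifolds}, Math. Res. Lett. 8 (2001), 171--188.

\bibitem{ACR} Avalos R., Cogo A., Royo Abrego A., {\em Bach-flat metrics and global regularity of conformal structures}, arXiv:2610.35257.

\bibitem{Be} Besse A. L., {\em Einstein Manifolds}, Springer, Berlin, 1987.

\bibitem{Bo} Bour V., {\em Fourth order curvature flows and geometric applications}, arXiv:1012.0342.

\bibitem{CN} Catino G., Ndiaye C. B., {\em Integral pinching results for manifolds with boundary}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 9 (2010), 785--813.

\bibitem{CGY02} Chang S.-Y. A., Gursky M. J., Yang P. C., {\em An equation of Monge--Amp\`ere type in conformal geometry, and four-manifolds of positive Ricci curvature}, Ann. of Math. 155 (2002), 709--787.

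\bibitem{CGY03} Chang S.-Y. A., Gursky M. J., Yang P. C., {\em A conformally invariant sphere theorem in four dimensions}, Publ. Math. Inst. Hautes \'Etudes Sci. 98 (2003), 105--143.

\bibitem{CGZ} Chang S.-Y. A., Gursky M. J., Zhang S., {\em A conformally invariant gap theorem characterizing $\CP^2$ via the Ricci flow}, Math. Z. 294 (2020), 721--746; arXiv:1809.05918.

\bibitem{CQ} Chang S.-Y. A., Qing J., {\em The zeta functional determinants on manifolds with boundary I. The formula}, J. Funct. Anal. 147 (1997), 327--362.

\bibitem{CQY} Chang S.-Y. A., Qing J., Yang P. C., {\em On the topology of conformally compact Einstein 4-manifolds}, Contemp. Math. 350 (2004), 49--61.

\bibitem{De} Derdzi\'nski A., {\em Self-dual K\"ahler manifolds and Einstein manifolds of dimension four}, Compositio Math. 49 (1983), 405--433.

\bibitem{Es} Escobar J. F., {\em The Yamabe problem on manifolds with boundary}, J. Differential Geom. 35 (1992), 21--84.

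\bibitem{GG} Gover A. R., Gursky M. J., {\em The anti-self-dual deformation complex and a conjecture of Singer}, arXiv:2307.12432.

\bibitem{Gu98} Gursky M. J., {\em The Weyl functional, de Rham cohomology, and K\"ahler--Einstein metrics}, Ann. of Math. 148 (1998), 315--337.

\bibitem{Gu99} Gursky M. J., {\em The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE}, Comm. Math. Phys. 207 (1999), 131--143.

\bibitem{Gu00} Gursky M. J., {\em Four-manifolds with $\delta W^+=0$ and Einstein constants of the sphere}, Math. Ann. 318 (2000), 417--431.

\bibitem{GL} Gursky M. J., LeBrun C., {\em On Einstein manifolds of non-negative sectional curvature}, Ann. Global Anal. Geom. 17 (1999), 315--328.

\bibitem{Ha} Hamilton R. S., {\em Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986), 153--179.

\bibitem{KS} Kinderlehrer D., Stampacchia G., {\em An Introduction to Variational Inequalities and Their Applications}, Academic Press, New York, 1980.

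\bibitem{La} Lai M., {\em Normalized Weyl energy and the differential topology of four-manifolds}, arXiv:2611.30761.

\bibitem{Le} Lee S., {\em Some uniformization problems for a fourth order conformal curvature}, arXiv:2305.08027.

\bibitem{Ma} Margerin C., {\em A sharp characterization of the smooth 4-sphere in curvature terms}, Comm. Anal. Geom. 6 (1998), 21--65.

\bibitem{Ob} Obata M., {\em The conjectures on conformal transformations of Riemannian manifolds}, J. Differential Geom. 6 (1971/72), 247--258.

\bibitem{Qi} Qing J., {\em On the rigidity for conformally compact Einstein manifolds}, Int. Math. Res. Not. (2003), 1141--1153.

\bibitem{St10} Streets J., {\em Asymptotic curvature decay and removal of singularities of Bach-flat metrics}, Trans. Amer. Math. Soc. 362 (2010), 1301--1324.

\bibitem{St12} Streets J., {\em The gradient flow of the $L^2$ curvature energy near the round sphere}, Adv. Math. 231 (2012), 328--356.

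\bibitem{TV05} Tian G., Viaclovsky J., {\em Bach-flat asymptotically locally Euclidean metrics}, Invent. Math. 160 (2005), 357--415.

\bibitem{TV08} Tian G., Viaclovsky J., {\em Volume growth, curvature decay, and critical metrics}, Comment. Math. Helv. 83 (2008), 889--911.

\bibitem{Zh} Zhang S., {\em Conformally invariant rigidity theorems on four-manifolds with boundary}, arXiv:2009.05164.

\end{thebibliography}
\end{document}
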